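\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{The Lower Bound in Lifshitz's Law\\ at Every Positive Subcritical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a droplet of diameter $L$ in the stochastic Ising model survives for a time of order at least $L^2$, in every dimension $d\geq2$ and at every positive temperature below the critical one. For any finite-range spin system with coexisting phases, we show that the mixing time in a cube of side $L$ is at least of order $L^2/\log L$.
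\end{abstract}

\section{Introduction}

Lifshitz \cite{Lif} argued that, below the critical temperature, a droplet of one Ising phase immersed in the other shrinks by mean curvature. A droplet of diameter $L$ should then disappear after a time of order $L^2$, and the Glauber dynamics in a cube of side $L$ with plus boundary condition should mix in a time of the same order. This prediction is known as \emph{Lifshitz's law}, see e.g.\ \cite{HF} and \cite{LMST}. At zero temperature it is proved in the plane (see \cite{CSS}, \cite{FSS}, \cite{CMST}, and \cite{LST}). Up to logarithms, it is also proved at zero temperature in dimension three \cite{CMST}, and so is its upper bound in all dimensions \cite{Lac}. Much less is known at a fixed positive temperature. Lubetzky, Martinelli, Sly, and Toninelli \cite{LMST} obtain the upper bound $L^{C\log L}$ in the plane, and Bodineau and Martinelli \cite{BM} obtain a lower bound of nearly the expected order for the logarithmic Sobolev constant. For the lifetime of a droplet and for the mixing time in total variation, we know of no earlier lower bound that is essentially better than linear in $L$.

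Here we prove the lower bound in Lifshitz's law, with no logarithmic loss. We do not address the upper bound. Our approach has a parallel in the proof of permanence for mass-action systems by Boros and Hofbauer \cite{BH}. They restrict the entropy-like function of Horn and Jackson \cite{HJ} to a subset $W$ of the species, absorb the other species into bounded time-dependent rate constants, and combine the resulting functions over many sets $W$. We work with sets of sites, for which the restricted function is the relative entropy of a marginal. For spin systems, these entropies go back to Holley \cite{Hol} and Holley and Stroock \cite{HS}, and the diffusive nature of their flux was pointed out by Fritz \cite{Fri}; see \cite{MT} for a recent use. The classical estimates have an error proportional to the size of the region, which is too large here, since a droplet carries only a surface-order amount of entropy. Our new step is to combine the sets by choosing $W$ at random, with a blurred boundary. The error then becomes proportional to the entropy itself.

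Sections~\ref{sec:not} and \ref{sec:glauber} fix the notation and the models, and Section~\ref{sec:main} contains the two theorems. The entropy estimate is built up in Section~\ref{sec:lemmata}, and the theorems are derived from it in Section~\ref{sec:proofs}. Two examples in Section~\ref{sec:examples} mark the limits of the method. Appendix~\ref{sec:digraph} shows which statement rests on which.

\section{Notations}\label{sec:not}

Distances in $\Z^d$ are taken in the maximum norm, and $\Lambda_L=\{x\in\Z^d : |x|\leq L\}$. The cardinality of a set $W$ is $|W|$.

Spins take values in a finite set $S$. For a configuration $\eta$, a site $x$, and $a\in S$, the configuration $\eta^{x,a}$ is obtained by setting the spin at $x$ to $a$. We put $\nabla_{x,a}g(\eta)=g(\eta^{x,a})-g(\eta)$.

For a probability measure $\mu$, we write $\mu(g)$ for the mean of $g$ and $\mu|_W$ for the marginal on the sites in $W$. The relative entropy is $H(\mu\,|\,\pi)=\mu(\log\frac{d\mu}{d\pi})$, and $\|\mu-\pi\|$ is the total variation distance.

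The letter $C$ stands for positive constants that may change from line to line. They depend only on $d$, $|S|$, and the numbers $r$ and $\eps$ of the next section.

\section{Glauber dynamics}\label{sec:glauber}

We recall only what is needed, and refer to \cite{Geo} and \cite{Lig} for background.

Fix an integer $r\geq1$ and $0<\eps<1$. Consider a bounded interaction of range $r$ on $S^{\Z^d}$, not necessarily translation invariant. Its single-site conditional probabilities $\gamma_x(a\,|\,\eta)$ depend only on the spins at the sites $y$ with $0<|y-x|\leq r$, and we assume that they are at least $\eps$. A probability measure is \emph{Gibbs in} $\Lambda$ if, for each $x\in\Lambda$, the law of $\eta_x$ given all other spins is $\gamma_x(\cdot\,|\,\eta)$. For $\Lambda=\Z^d$ we speak of a \emph{Gibbs measure}.

In a \emph{Glauber dynamics}, the spin at $x$ jumps to $a\neq\eta_x$ at a rate $c_x(\eta,a)\in[0,1/\eps]$. This rate depends only on the spins within distance $r$ of $x$, and it satisfies the detailed balance condition
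\[
\gamma_x(\eta_x\,|\,\eta)\,c_x(\eta,a)=\gamma_x(a\,|\,\eta)\,c_x(\eta^{x,a},\eta_x).
\]
We set $c_x(\eta,\eta_x)=0$. Freezing the spins outside $\Lambda_L$ to a configuration $\tau$ gives the dynamics \emph{with boundary condition} $\tau$, which is reversible for the finite-volume Gibbs measure $\pi_L^\tau$. Its \emph{mixing time} $\tmix(L,\tau)$ is the first time at which the law of the chain is within distance $1/4$ of $\pi_L^\tau$ for every initial state.

The \emph{Ising model} has $S=\{-1,+1\}$ and $\gamma_x(a\,|\,\eta)\propto\exp(\beta a\sum_{y\sim x}\eta_y)$, the sum being over the $2d$ nearest neighbors. For $d\geq2$ and $\beta_c<\beta<\infty$, its minus and plus phases $\pi^-$ and $\pi^+$ are distinct. Let $M_L(\eta)=\sum_{x\in\Lambda_{L/2}}\eta_x$. We use the following surface-order large deviation bound. For every such $d$ and $\beta$ there exists a $b>0$ such that
\begin{equation}\label{eq:LD}
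\pi^-(M_L\geq0)=\pi^+(M_L\leq0)\leq e^{-bL^{d-1}}\quad\text{for all large }L.
\end{equation}
For $d=2$ this is due to Schonmann \cite{Sch} and Chayes, Chayes, and Schonmann \cite{CCS}. For $d\geq3$ it is due to Pisztora \cite{Pis}, whose hypotheses hold for all $\beta>\beta_c$ by the results of Bodineau \cite{Bo1}, \cite{Bo2}.

As in \cite{BH}, it pays to work with a wider class of systems, one that is closed under forgetting coordinates. For a finite set $V\subseteq\Z^d$ and $x\in V$, let $N(x)=\{y\in V : |y-x|\leq r\}$.

\begin{definition}\label{def:bk}
A \emph{spin system with bounded kinetics} on $V$ consists of
\begin{itemize}
\item[(i)] a probability measure $\pi$ on $S^V$ under which each spin, given all the others, takes each value with probability at least $\eps$, and
\item[(ii)] an adapted jump process $(\eta_t)_{t\geq0}$ in $S^V$ that changes one spin at a time, the spin at $x$ jumping to $a$ with a predictable intensity $\lambda_t(x,a)\leq1/\eps$.
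\end{itemize}
A site $x$ is \emph{balanced} if $\lambda_t(x,a)=c_x(\eta_{t-},a)$ for a function $c_x$ that depends only on $a$ and the spins in $N(x)$ and satisfies
\begin{equation}\label{eq:db}
\pi(\eta)\,c_x(\eta,a)=\pi(\eta^{x,a})\,c_x(\eta^{x,a},\eta_x).
\end{equation}
The set of sites that are not balanced is denoted by $Z$.
\end{definition}

Frozen sites are balanced. If a Glauber dynamics is observed only in $V$, the unobserved spins affect nothing but the intensities near the boundary of $V$, and these remain bounded.

\section{Main results}\label{sec:main}

Bodineau and Martinelli \cite{BM} showed for the Ising model with plus boundary condition that, up to powers of $\log L$, the logarithmic Sobolev constant is at least $L^2$ and, for $d=2$, the inverse spectral gap is at least $L$. The first bound does not transfer to the mixing time in total variation. The second one does, but it gives no more than the linear bound that follows from the finite speed of propagation. Diffusive estimates in $L^2(\pi)$ are also available, see \cite{Dav} for the classical prototype and \cite{GH} and \cite{MSW} for many-body versions. However, the density of a droplet state is exponentially large in $L^{d-1}$, and an $L^2$ estimate has to pay this factor.

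Our first theorem gives the lower bound that Lifshitz's law predicts. Here the logarithmic Sobolev constant is the least $\alpha$ such that $\mathrm{Ent}(g^2)\leq\alpha\,\mathcal{E}(g,g)$ for all $g$, where $\mathcal{E}$ is the Dirichlet form.

\begin{theorem}\label{thm:ising}
Consider any Glauber dynamics of the Ising model with $d\geq2$ and $\beta_c<\beta<\infty$. There exists a $c>0$ such that the following hold for all large $L$ and every boundary condition $\tau$.
\begin{itemize}
\item[(i)] If the spins in $\Lambda_L$ have initial law $\pi^-|_{\Lambda_L}$, then
\[
\Prob\bigl(M_L(\eta_t)<0\text{ for all }t\leq cL^2\bigr)\geq1-e^{-cL^{d-1}}.
\]
\item[(ii)] We have $\tmix(L,\tau)\geq cL^2$.
\item[(iii)] For $\tau\equiv+1$, the logarithmic Sobolev constant is at least $cL^2$ and, if $d=2$, the inverse spectral gap is at least $cL$.
\end{itemize}
\end{theorem}

Part (iii) removes the logarithms from the bounds in \cite{BM}. For attractive rates, such as the heat bath rates, the monotone coupling extends (i) from $\tau\equiv+1$ to the dynamics on all of $\Z^d$, started from any configuration that equals $-1$ on $\Lambda_L$. Thus, a cubic droplet survives for a time $cL^2$, whatever surrounds it.

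The second theorem needs no monotonicity and no information on the phases. It says that a region in equilibrium can be disturbed from outside only at diffusive speed.

\begin{theorem}\label{thm:general}
Consider any interaction and any Glauber dynamics as in Section~\ref{sec:glauber}. For every $K>0$ there exists a $c>0$ such that the following hold for all large $L$.
\begin{itemize}
\item[(i)] Let $\nu$ be Gibbs in $\Lambda_L$. Run the dynamics on $\Z^d$, or in $\Lambda_L$ with any boundary condition, from an initial law whose marginal on $\Lambda_L$ is $\nu|_{\Lambda_L}$. Then the law $\mu_t$ at time $t$ satisfies
\[
\bigl\|\mu_t|_{\Lambda_{L/2}}-\nu|_{\Lambda_{L/2}}\bigr\|\leq L^{-K}\quad\text{for all }t\leq cL^2/\log L.
\]
\item[(ii)] If there is more than one Gibbs measure, then $\tmix(L,\tau)\geq cL^2/\log L$ for every $\tau$.
\end{itemize}
\end{theorem}

The order $L^2/\log L$ in (i) cannot be improved, see Section~\ref{sec:examples}. Our constants degenerate as $\eps\to0$, so we make no claim about zero temperature.

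\section{Lemmata}\label{sec:lemmata}

Throughout this section, a spin system with bounded kinetics is fixed. Only the last statement, Lemma~\ref{lem:final}, is used later.

A \emph{density} is a function $f\geq0$ on $S^V$ with $\pi(f)=1$. For $W\subseteq V$, let $f_W$ be the conditional expectation of $f$ under $\pi$ given the spins in $W$, and let
\[
H_W(f)=\pi(f_W\log f_W),\qquad \partial W=\{x\in W : N(x)\not\subseteq W\}.
\]
So $H_W(f)$ is the relative entropy of the marginals of $f\pi$ and $\pi$ on $W$. It plays the role of the function $V_W$ in \cite{BH}. We also put
\[
U_x(f)=\sum_{a\in S}\pi\bigl((\nabla_{x,a}\sqrt f)^2\bigr),\qquad
D_x(f)=\frac12\sum_{a\in S}\pi\bigl(c_x(\cdot,a)(\nabla_{x,a}\sqrt f)^2\bigr),
\]
the latter for balanced $x$ only. Definition~\ref{def:bk}(i) gives $\pi(\eta)\leq\pi(\eta^{x,a})/\eps$, and hence
\begin{equation}\label{eq:fe}
\sum_\eta\pi(\eta)\,g(\eta^{x,a})\leq C\,\pi(g)\quad\text{for all }g\geq0.
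\end{equation}

The first lemma records how these quantities react to a change of $W$.

\begin{lemma}\label{lem:static}
Let $f$ be a positive density and let $W\subseteq W'\subseteq V$. Then
\begin{itemize}
\item[(i)] $f_{W'}\leq\eps^{-|W'\setminus W|}f_W$ and $H_W(f)\leq H_{W'}(f)$,
\item[(ii)] $D_x(f_W)\leq D_x(f_{W'})$ if $x$ is balanced and $N(x)\subseteq W$,
\item[(iii)] $U_x(f_W)\leq C\,(H_W(f)-H_{W\setminus\{x\}}(f))$ if $x\in W$,
\item[(iv)] $U_x(f_{W\setminus\{y\}})\leq C\,(U_x(f_W)+U_y(f_W))$ if $x,y\in W$ are distinct.
\end{itemize}
\end{lemma}
\begin{proof}
The function $f_W$ is an average of $f_{W'}$ over the spins in $W'\setminus W$, with weights at least $\eps^{|W'\setminus W|}$. This and Jensen's inequality give (i).

For (ii), fix $a$ and values of the spins in $W$ such that $c_x(\eta,a)>0$. By \eqref{eq:db}, the ratio $\pi(\eta^{x,a})/\pi(\eta)$ does not depend on the spins outside $W$. Hence, the conditional law of those spins is unchanged when $\eta_x$ is replaced by $a$. So the pair $(f_W(\eta),f_W(\eta^{x,a}))$ is the conditional mean of the pair $(f_{W'}(\eta),f_{W'}(\eta^{x,a}))$. The claim follows from the convexity of $(u,v)\mapsto(\sqrt u-\sqrt v)^2$.

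For (iii) and (iv), let $F=f_W$. The function $G=f_{W\setminus\{x\}}$ does not depend on $\eta_x$, so $\nabla_{x,a}\sqrt F=\nabla_{x,a}(\sqrt F-\sqrt G)$. By \eqref{eq:fe}, we get $U_x(F)\leq C\pi((\sqrt F-\sqrt G)^2)$. Since $\log z\geq2(1-z^{-1/2})$,
\[
H_W(f)-H_{W\setminus\{x\}}(f)=\pi\bigl(F\log(F/G)\bigr)\geq2\pi\bigl(F-\sqrt{FG}\bigr)=\pi\bigl((\sqrt F-\sqrt G)^2\bigr),
\]
and (iii) follows.

Finally, both $f_{W\setminus\{y\}}(\eta)$ and $f_{W\setminus\{y\}}(\eta^{x,a})$ lie between the smallest and the largest value of $F$ on the configurations that agree with $\eta$ outside $\{x,y\}$. Any two of these configurations are joined by one change at $x$ and one change at $y$. Applying the triangle inequality and \eqref{eq:fe} yields (iv).
\end{proof}

Next, we look at the effect of a single site on $H_W$. An interior site dissipates entropy. A boundary site may bring entropy in, but the amount is controlled by the dissipation in a slightly larger set and by $U_x$. For a balanced site $x$, a positive density $f$, and $0<\theta\leq1/2$, let
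\[
T_x(f,W,\theta)=\sum_{\eta,a}\pi(\eta)f(\eta)\,c_x(\eta,a)\left[\left(\frac{f_W(\eta^{x,a})}{f_W(\eta)}\right)^{\theta}-1\right].
\]
This vanishes if $x\notin W$.

\begin{lemma}\label{lem:site}
Let $f$ be a positive density and let $x\in W$ be balanced.
\begin{itemize}
\item[(i)] If $N(x)\subseteq W$, then $T_x(f,W,1/2)=-D_x(f_W)$.
\item[(ii)] For all $0<\theta\leq1/2$ and $0<\kappa\leq1$,
\[
T_x(f,W,\theta)\leq\kappa\,D_x(f_{W\cup N(x)})+C\kappa^{-1}\theta^2\,U_x(f_W).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Write $F=f_W$ and $G=f_{W\cup N(x)}$, and let a prime denote evaluation at $\eta^{x,a}$. In the definition of $T_x$ we may replace the factor $f$ by $G$, since $c_x$ and $F$ depend only on the spins in $W\cup N(x)$. Symmetrizing by means of \eqref{eq:db}, we obtain
\[
T_x(f,W,\theta)=\frac12\sum_{\eta,a}\pi(\eta)\,c_x(\eta,a)\,B,\quad\text{where }B=G(q-1)+G'(q^{-1}-1)\text{ and }q=(F'/F)^\theta.
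\]
In case (i), we have $G=F$ and $B=-(\sqrt{F'}-\sqrt F)^2$.

For (ii), note that $B$ is symmetric in the two configurations, so we may assume $F'\geq F$. Then $q\geq1$ and $B=(q-1)(G-G'/q)$, where
\[
G-\frac{G'}q=\frac{G-G'}q+G\Bigl(1-\frac1q\Bigr)\leq2\sqrt G\,\bigl|\sqrt G-\sqrt{G'}\bigr|+G(q-1).
\]
With $z=\sqrt G\,(q-1)$, this gives
\[
B\leq2z\bigl|\sqrt G-\sqrt{G'}\bigr|+z^2\leq\kappa\bigl(\sqrt G-\sqrt{G'}\bigr)^2+2\kappa^{-1}z^2.
\]
Since $2\theta\leq1$, concavity gives $q-1\leq2\theta(\sqrt{F'/F}-1)$. Also, $G\leq CF$ by Lemma~\ref{lem:static}(i). Hence $z\leq C\theta(\sqrt{F'}-\sqrt F)$. Summing and using $c_x\leq1/\eps$ proves (ii).
\end{proof}

We now introduce the random set. Fix a nonempty $A\subseteq V$ and $\ell\geq2$, and let $\rho(x)$ be the distance from $x$ to $A$. Let $\xi_x$ $(x\in V)$ be exponential random variables of mean $1$, and let $\mathsf s$ be exponential of mean $\ell$. All of them are independent of each other and of the dynamics, and we write $\sP$ and $\sE$ for their law and expectation. Define
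\[
W_s=\{x\in V : \rho(x)+\xi_x\leq s\},\qquad \sW=W_{\mathsf s},\qquad \Phi(f)=\sE\,H_\sW(f).
\]
The time at which $x$ joins the growing set $W_s$ has the density
\[
p_x(s)=e^{-(s-\rho(x))}\one_{\{s\geq\rho(x)\}}.
\]
The exponential tail ensures that a site lies on the boundary only with a probability comparable to this density. Indeed, $x\in W_s$ requires $s\geq\rho(x)$, and each $y\in N(x)$ has $\sP(y\notin W_s)\leq e^{r}e^{-(s-\rho(x))}$. Therefore,
\begin{equation}\label{eq:prob}
\sP(x\in\partial W_s)\leq Cp_x(s),\qquad \sP(x\in\partial\sW)\leq\frac C\ell,\qquad \sP(x\in\sW)\leq e^{-\rho(x)/\ell}.
\end{equation}

The next two lemmata deal with the two terms on the right of Lemma~\ref{lem:site}(ii). After averaging, the first of them is smaller than the interior dissipation by a factor of order $1/\ell$.

\begin{lemma}\label{lem:absorb}
For every positive density $f$ and every balanced site $x$,
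\[
\ell\,\sE\bigl[\one_{\{x\in\partial\sW\}}D_x(f_{\sW\cup N(x)})\bigr]\leq C\,\sE\bigl[\one_{\{N(x)\subseteq\sW\}}D_x(f_\sW)\bigr].
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:static}(ii), the function $k(s)=\sE\,D_x(f_{W_s\cup N(x)})$ is nondecreasing. The set $W_s\cup N(x)$ is independent of the variables $\xi_y$ with $y\in N(x)$, and these variables decide whether $x\in\partial W_s$ and whether $N(x)\subseteq W_s$. So, by \eqref{eq:prob}, the left side is at most
\[
C\int_0^\infty e^{-s/\ell}k(s)\,p_x(s)\,ds.
\]
There is a constant $s_0$, depending only on $d$ and $r$, such that $\sP(N(x)\subseteq W_u)\geq1/2$ for $u\geq\rho(x)+s_0$. Hence, for every $s\geq\rho(x)$, the expectation on the right side is at least
\[
\frac12\int_{s+s_0}^\infty\frac{e^{-u/\ell}}\ell\,k(u)\,du\geq\frac12e^{-s_0}e^{-s/\ell}k(s).
\]
It remains to integrate this bound against the probability density $p_x$.
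\end{proof}

The second term is where the blurred boundary is needed. It is bounded by the rate at which the entropy of $W_s$ grows with $s$, and thus by $\Phi$ itself.

\begin{lemma}\label{lem:blur}
For every positive density $f$,
\[
\sum_{x\in V}\sE\bigl[\one_{\{x\in\partial\sW\}}U_x(f_\sW)\bigr]\leq\frac C\ell\,\Phi(f).
\]
\end{lemma}
\begin{proof}
Fix $s$ and let $u_x=\sE\,U_x(f_{W_s\cup\{x\}})$. For $y\in N(x)\setminus\{x\}$, let
\[
Q_{xy}=\sE\bigl[\one_{\{x\in W_s,\ y\notin W_s\}}U_x(f_{W_s})\bigr].
\]
We claim that
\begin{equation}\label{eq:Q}
Q_{xy}\leq C\bigl(p_x(s)u_x+p_y(s)u_y\bigr).
\end{equation}
If $s<\rho(x)$, then $Q_{xy}=0$. If $\rho(x)\leq s\leq\rho(x)+r+1$, then $Q_{xy}\leq u_x$ and $p_x(s)\geq e^{-r-1}$. For larger $s$, each of $x$ and $y$ belongs to $W_s$ with probability at least $1/2$, and $\sP(y\notin W_s)=p_y(s)\leq e^rp_x(s)$. Independence and Lemma~\ref{lem:static}(iv) then give
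\begin{align*}
Q_{xy}&\leq p_y(s)\,\sE\,U_x\bigl(f_{(W_s\cup\{x\})\setminus\{y\}}\bigr)\\
&\leq Cp_y(s)\,\sE\bigl[U_x(f_{W_s\cup\{x,y\}})+U_y(f_{W_s\cup\{x,y\}})\bigr]\leq2Cp_y(s)(u_x+u_y).
\end{align*}
This proves \eqref{eq:Q}.

The function $\overline H(s)=\sE\,H_{W_s}(f)$ is affine in each of the probabilities $\sP(x\in W_s)$. So it is Lipschitz, and, as in Russo's formula, for almost every $s$,
\[
\overline H'(s)=\sum_{x\in V}p_x(s)\,\sE\bigl[H_{W_s\cup\{x\}}(f)-H_{W_s\setminus\{x\}}(f)\bigr].
\]
Summing \eqref{eq:Q} and applying Lemma~\ref{lem:static}(iii), we find
\[
\sum_{x\in V}\sE\bigl[\one_{\{x\in\partial W_s\}}U_x(f_{W_s})\bigr]\leq C\sum_{x\in V}p_x(s)u_x\leq C\,\overline H'(s).
\]
Since $\overline H(0)=0$, integration by parts gives $\sE\,\overline H'(\mathsf s)=\ell^{-1}\sE\,\overline H(\mathsf s)=\ell^{-1}\Phi(f)$.
\end{proof}

We can now show that $\Phi$ grows at a relative rate of order at most $\ell^{-2}$. To obtain exponentially small probabilities later, we prove this for the process conditioned on an arbitrary event. Estimating a probability through the entropy of the conditioned law is a classical device, see e.g.\ \cite{Csi}.

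\begin{lemma}\label{lem:growth}
Let $E$ be an event with $\Prob(E)>0$ and let $I=-\log\Prob(E)$. Let $f_t$ be the density of the conditional law of $\eta_t$ given $E$. Then, for all $t\geq0$,
\[
\Phi(f_t)\leq\Phi(f_0)+CI+\frac C{\ell^2}\int_0^t\Phi(f_u)\,du+Ct\sum_{x\in Z}e^{-\rho(x)/\ell}.
\]
\end{lemma}
\begin{proof}
Fix $0<\delta<1$. Let $g_u=(1-\delta)f_u+\delta$ and $\varphi_u=\sE\log(g_u)_\sW$, so that $\Phi(g_u)=\pi(g_u\varphi_u)$. The intensities are bounded and $\Prob(E)>0$, so $f_u$ is Lipschitz in $u$. Hence $\varphi_u$ is bounded and Lipschitz in $u$. For almost every $u$,
\[
\pi(g_u\,\partial_u\varphi_u)=\sE\,\pi\bigl(\partial_u(g_u)_\sW\bigr)=0.
\]
Let $J$ be the sum of the jumps $\varphi_u(\eta_u)-\varphi_u(\eta_{u-})$ over $0<u\leq t$. Along every path,
\[
\varphi_t(\eta_t)-\varphi_0(\eta_0)=J+\int_0^t(\partial_u\varphi_u)(\eta_u)\,du.
\]
Average this identity with weight $1-\delta$ over the conditioned process, and with weight $\delta$ over a constant path of law $\pi$. The result is
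\begin{equation}\label{eq:J}
\Phi(g_t)-\Phi(g_0)=(1-\delta)\,\Exp[J\,|\,E].
\end{equation}

Let $m_x=\ell$ if $x$ is balanced and $x\in\partial\sW$, and let $m_x=2$ otherwise. By \eqref{eq:prob}, there is a constant $m$, of the same type as $C$, with $\sE\,m_x\leq m$ for all $x$. Put
\[
\psi_u^{x,a}=m\bigl(e^{\nabla_{x,a}\varphi_u/m}-1\bigr).
\]
By the exponential martingale formula for jump processes, the random variable
\[
\exp\Bigl(\frac1m\Bigl[J-\int_0^t\sum_{x,a}\lambda_u(x,a)\,\psi_u^{x,a}(\eta_u)\,du\Bigr]\Bigr)
\]
has mean one. Its conditional mean given $E$ is therefore at most $e^I$. By Jensen's inequality,
\begin{equation}\label{eq:mart}
(1-\delta)\,\Exp[J\,|\,E]\leq mI+\int_0^t\sum_{x\in V}\Gamma_u(x)\,du,
\end{equation}
where $\Gamma_u(x)=(1-\delta)\,\Exp[\sum_a\lambda_u(x,a)\psi_u^{x,a}(\eta_u)\,|\,E]$.

Write $G=(g_u)_\sW$. The function $z\mapsto e^z-1$ is convex and vanishes at zero, and the weights $m_x/m$ have $\sE$-mean at most one. Hence
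\begin{equation}\label{eq:split}
\psi_u^{x,a}(\eta)\leq\sE\left[m_x\left(\Bigl(\frac{G(\eta^{x,a})}{G(\eta)}\Bigr)^{1/m_x}-1\right)\right].
\end{equation}

Let $x$ be balanced. We have $\psi_u^{x,a}\geq\nabla_{x,a}\varphi_u$, and \eqref{eq:db} gives $\sum_a\pi(c_x(\cdot,a)\nabla_{x,a}\varphi_u)=0$. So the weight $(1-\delta)f_u$ in $\Gamma_u(x)$ can be replaced by $g_u$ without decreasing the value. By \eqref{eq:split} and Lemma~\ref{lem:site},
\begin{align*}
\Gamma_u(x)&\leq\sE\bigl[m_x\,T_x(g_u,\sW,1/m_x)\bigr]\\
&\leq-2\,\sE\bigl[\one_{\{N(x)\subseteq\sW\}}D_x(G)\bigr]+\kappa\ell\,\sE\bigl[\one_{\{x\in\partial\sW\}}D_x((g_u)_{\sW\cup N(x)})\bigr]+\frac C{\kappa\ell}\,\sE\bigl[\one_{\{x\in\partial\sW\}}U_x(G)\bigr].
\end{align*}
By Lemma~\ref{lem:absorb}, the first two terms have a nonpositive sum once $\kappa$ is a small enough constant. By Lemma~\ref{lem:blur}, the sum of $\Gamma_u(x)$ over all balanced sites is then at most $C\ell^{-2}\Phi(g_u)$.

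Let $x\in Z$. Here we use only $\lambda_u\leq1/\eps$ and $(1-\delta)f_u\leq g_u$. The expression inside the expectation in \eqref{eq:split} vanishes unless $x\in\sW$, so
\[
\Gamma_u(x)\leq\frac2\eps\sum_a\sE\Bigl[\one_{\{x\in\sW\}}\sum_\eta\pi(\eta)\sqrt{G(\eta)G(\eta^{x,a})}\Bigr]\leq C\,\sP(x\in\sW)\leq Ce^{-\rho(x)/\ell},
\]
by the Cauchy--Schwarz inequality, \eqref{eq:fe}, and \eqref{eq:prob}.

Insert these bounds into \eqref{eq:J} and \eqref{eq:mart}. Since $\Phi$ is continuous on the compact set of densities, we may let $\delta\to0$.
\end{proof}

Gronwall's inequality turns this into an estimate that no longer mentions the random set.

\begin{lemma}\label{lem:final}
Let $A\subseteq V$ be nonempty, $R>0$, and $h\geq0$, and let $B$ be the set of sites of $V$ at distance less than $R$ from $A$. Assume that all sites of $B$ are balanced, and that the law $\nu_0$ of $\eta_0$ satisfies $\nu_0\leq e^h\pi$ and $\nu_0|_B=\pi|_B$. Let $\Prob(E)>0$, and let $\mu_t$ be the conditional law of $\eta_t$ given $E$. Then, for all $\ell\geq\max(2,\log(2|A|))$ and $t\geq0$,
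\[
H\bigl(\mu_t|_A\,\big|\,\pi|_A\bigr)\leq Ce^{Ct/\ell^2}\Bigl(\log\frac1{\Prob(E)}+(h+t|Z|)\,e^{-R/\ell}\Bigr).
\]
\end{lemma}
\begin{proof}
We keep the notation of Lemma~\ref{lem:growth}. Since $\mu_0\leq e^I\nu_0$, we have $H_W(f_0)\leq I$ for $W\subseteq B$, and $H_W(f_0)\leq I+h$ for every $W$. The set $\sW$ is contained in $B$ unless $\mathsf s\geq R$. Hence $\Phi(f_0)\leq I+he^{-R/\ell}$. As $\rho\geq R$ on $Z$, Lemma~\ref{lem:growth} and Gronwall's inequality yield
\[
\Phi(f_t)\leq Ce^{Ct/\ell^2}\bigl(I+(h+t|Z|)e^{-R/\ell}\bigr).
\]
For $s\geq\ell$, we have $\sP(A\not\subseteq W_s)\leq|A|e^{-s}\leq1/2$. So $A\subseteq\sW$ with probability at least $1/(2e)$, and Lemma~\ref{lem:static}(i), extended to all densities by continuity, gives $H_A(f_t)\leq2e\,\Phi(f_t)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:ising} and \ref{thm:general}}\label{sec:proofs}

In both proofs we apply Lemma~\ref{lem:final} with $A=\Lambda_{L/2}$. All statements are for large $L$.

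\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Take $V=\Lambda_{L+r}$ and $\pi=\pi^-|_V$. The sites of $\Lambda_L$ are balanced because $\pi^-$ is a Gibbs measure, and the other sites of $V$ are balanced because they are frozen. So $Z=\emptyset$. The initial law $\nu_0$ is $\pi^-|_{\Lambda_L}$ on $\Lambda_L$, and it is concentrated on $\tau$ on $V\setminus\Lambda_L$. Given the spins in $\Lambda_L$, the measure $\pi$ assigns probability at least $\eps^{|V\setminus\Lambda_L|}$ to $\tau$. Thus, the assumptions of Lemma~\ref{lem:final} hold with $R=L/2$ and $h=CL^{d-1}$.

Let $\ell=L/n$, where $n$ is a large constant, and let $t\leq\ell^2$. Suppose that the event $E=\{M_L(\eta_t)\geq0\}$ has positive probability. Given $E$, the law of $\eta_t$ is concentrated on $\{M_L\geq0\}$. By \eqref{eq:LD}, its relative entropy on $A$ is at least $bL^{d-1}$. Lemma~\ref{lem:final} now gives
\[
bL^{d-1}\leq C\log\frac1{\Prob(E)}+CL^{d-1}e^{-n/2}.
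\]
Fix $n$ such that the last term is at most $bL^{d-1}/2$. Then there is a $c_1>0$, independent of $L$ and $\tau$, such that
\begin{equation}\label{eq:fixed}
\Prob\bigl(M_L(\eta_t)\geq0\bigr)\leq e^{-c_1L^{d-1}}\quad\text{for all }t\leq L^2/n^2.
\end{equation}

Let $\sigma$ be the first time at which $M_L\geq0$. The total jump rate is at most $CL^d$. By the strong Markov property, with probability at least $e^{-C}$ the chain does not move for a time $L^{-d}$ after $\sigma$. Summing \eqref{eq:fixed} over the multiples of $L^{-d}$, we get
\[
\Prob\bigl(\sigma\leq L^2/(2n^2)\bigr)\leq CL^{d+2}e^{-c_1L^{d-1}}.
\]
Since $d\geq2$, this proves (i).

The same argument with $\pi^+$ in place of $\pi^-$ shows that the chain started from $\pi^+|_{\Lambda_L}$ keeps $M_L>0$ up to time $cL^2$, with probability tending to one. Up to that time, the laws of the two chains are therefore at distance more than $1/2$, and they cannot both be within $1/4$ of $\pi_L^\tau$. This proves (ii).

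For (iii), let $\tau\equiv+1$ and $t=cL^2$, and let $\nu_t$ be the law at time $t$ of the chain in (i), viewed on $\Lambda_L$. Its initial law is a mixture of finite-volume Gibbs measures on $\Lambda_L$, so it is at most $e^{CL^{d-1}}\pi_L^+$. We have $\nu_t(M_L<0)\geq3/4$ by (i). Since $\pi_L^+$ stochastically dominates $\pi^+|_{\Lambda_L}$, we have $\pi_L^+(M_L<0)\leq e^{-bL^{d-1}}$ by \eqref{eq:LD}. Consequently,
\[
H(\nu_t\,|\,\pi_L^+)\geq\tfrac34bL^{d-1}-\log2\qquad\text{and}\qquad\|\nu_t-\pi_L^+\|\geq\tfrac12.
\]
On the other hand, for a reversible chain with logarithmic Sobolev constant $\alpha$, the relative entropy decays by a factor $e^{-4t/\alpha}$, and the $L^2$ distance by a factor $e^{-t\,\mathrm{gap}}$, see \cite{DS}. Hence
\[
H(\nu_t\,|\,\pi_L^+)\leq e^{-4t/\alpha}\,CL^{d-1}\qquad\text{and}\qquad\|\nu_t-\pi_L^+\|\leq e^{CL^{d-1}-t\,\mathrm{gap}}.
\]
Comparing these bounds shows that $t/\alpha$ is bounded and that $t\,\mathrm{gap}\leq CL^{d-1}$. After decreasing $c$, we obtain (iii).
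\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For (i), observe the process only on $V=\Lambda_L$, and take $\pi=\nu|_V$. This is a spin system with bounded kinetics in which all sites of $\Lambda_{L-r}$ are balanced. The assumptions of Lemma~\ref{lem:final} hold with $R=L/4$ and $h=0$. Let $E$ be the whole probability space, let $\ell=L/(n\log L)$ with a constant $n\geq1$, and let $t\leq\ell^2\log L=L^2/(n^2\log L)$. Then
\[
H\bigl(\mu_t|_A\,\big|\,\nu|_A\bigr)\leq CL^C\cdot L^2\cdot|V|\cdot L^{-n/4}.
\]
For $n$ large enough, this is at most $L^{-2K}$, and Pinsker's inequality gives (i).

If there is more than one Gibbs measure, then there are two distinct extremal ones, and they are mutually singular \cite[Chapter~7]{Geo}. So the distance between their marginals on $\Lambda_{L/2}$ tends to one. Start the chain with boundary condition $\tau$ from the restriction to $\Lambda_L$ of either measure. By (i), the two laws stay at distance more than $1/2$ up to time $cL^2/\log L$, and (ii) follows.
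\end{proof}

\section{Examples}\label{sec:examples}

Both examples have $d=1$ and $S=\{-1,+1\}$. They are best described through the wall variables $w_x=\one_{\{\eta_x\neq\eta_{x+1}\}}$.

\subsection{An example in which the diffusive time scale is attained}

Take the zero interaction, and flip the spin at $x$ at rate $1$ whenever $\eta_{x-1}\neq\eta_{x+1}$. The rate does not depend on $\eta_x$, so this is a Glauber dynamics. A flip at $x$ exchanges $w_{x-1}$ and $w_x$, and thus the walls perform the symmetric exclusion process. Let the initial spins be independent and uniform in $\Lambda_L$, and equal to $+1$ elsewhere. This law is Gibbs in $\Lambda_L$. The means of the wall variables solve the discrete heat equation, so
\[
\Exp\,w_0(t)=\tfrac12\,\Prob(-L-1\leq X_t\leq L),
\]
where $X$ is a random walk from the origin that jumps to each neighbor at rate $1$. At time $t=cL^2/\log L$, this differs from its initial value $1/2$ by $L^{-1/(4c)+o(1)}$. Hence, the order of the time in Theorem~\ref{thm:general}(i) is sharp.

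\subsection{An example with a stationary Gibbs measure but no detailed balance}

Flip the spin at $x$ at rate $1$ whenever $w_{x-1}=1$ and $w_x=0$. Now the walls perform the totally asymmetric exclusion process. The one-dimensional Ising measure under which the walls are independent with density $1/4$ is stationary. Start from this measure on $\{x\geq-L-1\}$, and copy the spin at $-L-1$ to all sites on its left. The resulting law is Gibbs in $\Lambda_L$. The leftmost wall moves to the right as a Poisson process of rate $3/4$, see \cite[Section~VIII.4]{Lig}. Therefore, $\Exp\,w_0(2L)\to0$ as $L\to\infty$, whereas $\Exp\,w_0(0)=1/4$. The disturbance reaches the origin in linear time. So detailed balance cannot be weakened to stationarity, which is what complex balance amounts to for the master equation.

\appendix
\section{The digraph of the implications}\label{sec:digraph}

\begin{center}
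\begin{tikzpicture}[>=stealth]
\node (A) at (0,0) {L\,\ref{lem:static}};
\node (B) at (3,1.2) {L\,\ref{lem:site}};
\node (C) at (3,0) {L\,\ref{lem:absorb}};
\node (D) at (3,-1.2) {L\,\ref{lem:blur}};
\node (E) at (6,0) {L\,\ref{lem:growth}};
\node (F) at (9,0) {L\,\ref{lem:final}};
\node (G) at (12,0.7) {T\,\ref{thm:ising}};
\node (H) at (12,-0.7) {T\,\ref{thm:general}};
\foreach \s/\t in {A/B,A/C,A/D,B/E,C/E,D/E,E/F,F/G,F/H}
  \draw[->] (\s) -- (\t);
\end{tikzpicture}
\end{center}

\begin{thebibliography}{99}
\small
\bibitem{Bo1} T.~Bodineau, Slab percolation for the Ising model, \emph{Probab. Theory Related Fields} 132 (2005), 83--118.
\bibitem{Bo2} T.~Bodineau, Translation invariant Gibbs states for the Ising model, \emph{Probab. Theory Related Fields} 135 (2006), 153--168.
\bibitem{BM} T.~Bodineau and F.~Martinelli, Some new results on the kinetic Ising model in a pure phase, \emph{J. Stat. Phys.} 109 (2002), 207--235.
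\bibitem{BH} B.~Boros and J.~Hofbauer, Permanence of weakly reversible mass-action systems with a single linkage class, arXiv:1903.03071 (2019).
\bibitem{CMST} P.~Caputo, F.~Martinelli, F.~Simenhaus, and F.~L.~Toninelli, ``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion, \emph{Comm. Pure Appl. Math.} 64 (2011), 778--831.
\bibitem{CCS} J.~T.~Chayes, L.~Chayes, and R.~H.~Schonmann, Exponential decay of connectivities in the two-dimensional Ising model, \emph{J. Stat. Phys.} 49 (1987), 433--445.
\bibitem{CSS} L.~Chayes, R.~H.~Schonmann, and G.~Swindle, Lifshitz' law for the volume of a two-dimensional droplet at zero temperature, \emph{J. Stat. Phys.} 79 (1995), 821--831.
\bibitem{Csi} I.~Csisz\'ar, Sanov property, generalized $I$-projection and a conditional limit theorem, \emph{Ann. Probab.} 12 (1984), 768--793.
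\bibitem{Dav} E.~B.~Davies, Heat kernel bounds, conservation of probability and the Feller property, \emph{J. Anal. Math.} 58 (1992), 99--119.
\bibitem{DS} P.~Diaconis and L.~Saloff-Coste, Logarithmic Sobolev inequalities for finite Markov chains, \emph{Ann. Appl. Probab.} 6 (1996), 695--750.
\bibitem{FSS} L.~R.~Fontes, R.~H.~Schonmann, and V.~Sidoravicius, Stretched exponential fixation in stochastic Ising models at zero temperature, \emph{Comm. Math. Phys.} 228 (2002), 495--518.
\bibitem{Fri} J.~Fritz, On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan, \emph{Comm. Math. Phys.} 133 (1990), 331--352.
\bibitem{Geo} H.-O.~Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.
\bibitem{GH} D.~Gosset and Y.~Huang, Correlation length versus gap in frustration-free systems, \emph{Phys. Rev. Lett.} 116 (2016), 097202.
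\bibitem{Hol} R.~Holley, Free energy in a Markovian model of a lattice spin system, \emph{Comm. Math. Phys.} 23 (1971), 87--99.
\bibitem{HS} R.~Holley and D.~Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, \emph{Comm. Math. Phys.} 55 (1977), 37--45.
\bibitem{HJ} F.~Horn and R.~Jackson, General mass action kinetics, \emph{Arch. Rational Mech. Anal.} 47 (1972), 81--116.
\bibitem{HF} D.~A.~Huse and D.~S.~Fisher, Dynamics of droplet fluctuations in pure and random Ising systems, \emph{Phys. Rev. B} 35 (1987), 6841--6846.
\bibitem{Lac} H.~Lacoin, Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension, \emph{Comm. Math. Phys.} 318 (2013), 291--305.
\bibitem{LST} H.~Lacoin, F.~Simenhaus, and F.~L.~Toninelli, Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow, \emph{J. Eur. Math. Soc.} 16 (2014), 2557--2615.
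\bibitem{Lif} I.~M.~Lifshitz, Kinetics of ordering during second-order phase transitions, \emph{Sov. Phys. JETP} 15 (1962), 939--942.
\bibitem{Lig} T.~M.~Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{LMST} E.~Lubetzky, F.~Martinelli, A.~Sly, and F.~L.~Toninelli, Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality, \emph{J. Eur. Math. Soc.} 15 (2013), 339--386.
\bibitem{MT} I.~Marcovici and S.~Taati, Positive-rate PCA and IPS with stationary Bernoulli measures are rapidly forgetful, arXiv:2605.16904 (2026).
\bibitem{MSW} R.~Masaoka, T.~Soejima, and H.~Watanabe, Rigorous lower bound of the dynamical critical exponent of the Ising model, \emph{J. Stat. Phys.} 192 (2025).
\bibitem{Pis} A.~Pisztora, Surface order large deviations for Ising, Potts and percolation models, \emph{Probab. Theory Related Fields} 104 (1996), 427--466.
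\bibitem{Sch} R.~H.~Schonmann, Second order large deviation estimates for ferromagnetic systems in the phase coexistence region, \emph{Comm. Math. Phys.} 112 (1987), 409--422.
\end{thebibliography}

\end{document}
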